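\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\renewcommand{\a}{\mathfrak a}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bg}{\mathbf g}
\newcommand{\bm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\Q}{\mathsf Q}
\newcommand{\T}{\mathsf T}
\newcommand{\K}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\newcommand{\hh}{[[\hbar]]}
\newcommand{\eps}{\varepsilon}
\newcommand{\CE}{\partial_{\rm CE}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
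\DeclareMathOperator{\CYB}{CYB}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Quasi-Lie bialgebras and quantization of arbitrary dynamical $r$-matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Poisson complex attached to a generic quasi-Lie bialgebra
is acyclic. We use this to quantize every classical dynamical $r$-matrix
on a finite-dimensional Lie algebra, triangular or not and over an
arbitrary base subalgebra, and to classify the quantizations.
\end{abstract}
\maketitle

\section{Introduction}

This paper does two things. It proves that every classical dynamical
$r$-matrix is the limit of a dynamical twist, and it determines all
such twists up to gauge equivalence.

A dynamical $r$-matrix is attached to a Lie algebra $\g$, a subalgebra
$\a$ called the base, and an element $Z\in(\wedge^3\g)^\g$. It is an
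equivariant function $r:\a^*\to\wedge^2\g$ satisfying
$\CYB(r)-\Alt(dr)=Z$. Xu \cite{X2} asked whether such functions can
always be quantized, and Enriquez and Etingof \cite{EE1} conjectured that
they can; see \cite[Conjecture 0.1]{C}.

For $Z=0$ and abelian $\a$, Etingof and Nikshych \cite{EN} settled the
completely degenerate case, in which $r$ takes values in $\g\wedge\a$,
and Xu \cite{X1} settled the nondegenerate and splittable cases. Alekseev
and Calaque \cite{AC} extended the nondegenerate case to nonabelian $\a$.
Calaque \cite{C} treated formal $r$-matrices with $Z=0$ when $\a$ has an
invariant complement, or is abelian and has a complementary subalgebra.
For $Z\ne0$ there are quantizations of particular families
\cite{ESS,EE1,EE2} and of constant $r$-matrices \cite{EH1}. Halbout
\cite{H} considered abelian bases with an invariant complement, assuming
that $Z$ comes from a constant $r$-matrix and allowing $\g$ to be deformed.

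We prove the conjecture with no condition on $\g$, $\a$, $Z$ or $r$
(Theorem~\ref{main}). The Lie algebra is not deformed, and the twist is
defined wherever $r$ is. If $Z$ comes from an invariant symmetric tensor,
the associator may be taken to be a Drinfeld associator. Hence every
quasitriangular dynamical $r$-matrix is the limit of a solution of the
quantum dynamical Yang--Baxter equation.

The idea is to enlarge the problem until its obstructions disappear. We
replace $\g$ by a generic quasi-Lie bialgebra and $r$ by a generic
polyvector field, and find that the resulting deformation complex is
acyclic. Deriving formality from quantization of Lie bialgebras is an
idea of Tamarkin \cite{T}, applied to quasi-Poisson manifolds in \cite{H}.
We rely on the quantization of quasi-Lie bialgebras \cite{EH2,SS} and on
the methods of \cite{EH2}. The final passage from a star-product with a
quantum momentum map to a twist is that of \cite{AC}.

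The paper is arranged in the following way.

In Section 2 we study natural operations on quasi-Lie bialgebras and
construct the associator.

In Section 3 we define the universal Poisson complex and compute its
cohomology.

In Section 4 we construct a universal star-product and its momentum map.

In Section 5 we specialize these to dynamical $r$-matrices and prove the
main theorem.

\section{Generic quasi-Lie bialgebras}

\subsection{Natural operations}

We work over $\C$ and use the Koszul sign rule. The space $\wedge^q$ has
degree $q$, and the Schouten bracket has degree $-1$. The symbol $\Alt$
applied to a tensor denotes the signed sum over all permutations of its
factors.

A quasi-Lie bialgebra \cite{Dr1} is a Lie algebra $\bg$ with an element
$\varphi\in\wedge^3\bg$ and a map $\delta:\bg\to\wedge^2\bg$ such that
$\delta$ extends to a derivation of the product and the bracket of
$\wedge\bg$, and
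\[
\delta\varphi=0,\qquad \delta^2=[\varphi,\cdot\,].
\]
Let $\Q$ be the prop defined by these operations and relations. For Schur
functors $X,Y$ of $\bg$, the space $\Q(X,Y)$ consists of the natural
operations from $X$ to $Y$. We often write identities in $\Q$ with
elements. We give the bracket, $\delta$ and $\varphi$ the {\em weights}
$0$, $1$ and $2$. Every generator has an output, so $\Q(X,\one)=0$ if $X$
has positive degree.

Let $L$ be the tautological functor from Lie algebras to vector spaces.
Below, $F$ and $G$ are subquotients of sums of tensor powers of $L$. Write
$F(k)$ for the multilinear part of the value of $F$ on the free Lie
algebra with $k$ generators, which we call {\em letters}, and put
\[
\langle F,G\rangle=\bigoplus_k\bigl(F(k)\otimes G(k)\bigr)_{S_k}.
\]
Exactness of a sequence of functors will always mean exactness on these
multilinear parts. For instance, the Chevalley--Eilenberg complex
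\begin{equation}\label{CE}
\cdots\xrightarrow{\CE}\wedge^3L\xrightarrow{\CE}\wedge^2L
\xrightarrow{\CE}L\to L^{ab}\to0
\end{equation}
is exact. Put $M=\wedge^3L/\CE(\wedge^4L)$.

The structure theorem for the prop of Lie bialgebras (see \cite{E,EH2})
says that its space of operations from $X$ to $Y$ is
$\langle X(L),Y(L)\rangle$. The first factor records cobrackets, which
split the inputs into letters, and the second records the brackets applied
afterwards. We write $X$ for $X(L)$. Precomposition with $\delta$ is
induced by $\CE$ on the first factor. The next statement is due to
Enriquez and Halbout \cite{EH2}; we recall the argument.

\begin{proposition}\label{gr}
Filter $\Q$ by the powers of the ideal generated by $\varphi$. Then
$\gr^j\Q(X,Y)=\langle X\otimes S^jM,Y\rangle$.
\end{proposition}

\begin{proof}
In $\gr\Q$ the map $\delta$ is a Lie cobracket which kills $\varphi$, so
the right side maps onto the left. Twisting a Lie bialgebra by a generic
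$f\in\wedge^2\bg$ gives a morphism from $\Q$ to the prop of Lie bialgebras
with a free element $f$. In the lowest order in $f$, the composite is
induced by $\CE:M\to\wedge^2L$, which is injective by \eqref{CE}.
\end{proof}

Postcomposition with $\delta$ is a differential on
$\langle F,\wedge^\bullet L\rangle$. It replaces a letter $z$ by
$[z',z'']$ in the first factor and by $\frac12z'\wedge z''$ in the second,
and sums over the letters. This description makes sense for every $F$ and
is natural in $F$.

\begin{lemma}\label{free}
The complex $\bigl(\langle L\otimes F,\wedge^\bullet L\rangle,\delta\bigr)$
is acyclic for every $F$.
\end{lemma}

\begin{proof}
Write $\delta=\delta'+\delta''$, where $\delta'$ acts on the letters of the
distinguished factor $L$. The number of brackets in the second factor is
preserved. Once it is fixed, the bicomplex has finitely many terms in each
degree. So it suffices to show that $\delta'$ is acyclic.

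By the PBW theorem, $L$ is a natural direct summand of the augmentation
ideal of its enveloping algebra. The multilinear parts of this ideal are
the regular representations. Hence our complex is a direct summand of a
sum of complexes $G_1\to G_2\to\cdots$. Here $G_j$ is the space of
operations in the Gerstenhaber operad with arguments $z_1,\dots,z_j$ and a
fixed set of further arguments, and
\[
\delta'u=(-1)^{|u|}\sum_{i=1}^j(-1)^{i-1}
u(z_1,\dots,z_i\wedge z_{i+1},\dots,z_{j+1}).
\]
Put $\eta u=(-1)^{|u|}u(1,z_1,\dots,z_{j-1})$ for $j\ge2$, and $\eta=0$ on
$G_1$. The term $i=1$ of $\eta\delta'u$ is $u$, and the other terms add up
to $-\delta'\eta u$.
\end{proof}

Let $\Q_x(X,Y)$ be the space of operations which depend linearly on one
more argument $x\in\bg$, subject to $\delta x=0$. It is the cokernel of
the map
\begin{equation}\label{pre}
\Q(\wedge^2\bg\otimes X,Y)\to\Q(\bg\otimes X,Y),\qquad
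E\mapsto E(\delta x).
\end{equation}
In $\Q_x$ we have $[\varphi,x]=\delta^2x=0$. Thus $\ad_x$ commutes with
every operation in $\Q$.

\begin{lemma}\label{inj}
The map \eqref{pre} is injective.
\end{lemma}

\begin{proof}
Suppose that $E(\delta x)=0$ and that $E$ has a nonzero symbol in $\gr^j$.
This symbol is killed by $\CE:\wedge^2L\to L$. By \eqref{CE} it comes from
a nonzero element $e\in\langle M\otimes X\otimes S^jM,Y\rangle$. Thus
$E(f)=E'(\delta f)+E''(f)$, where $E'$ lifts $e$ and $E''$ has filtration
at least $j+1$. We obtain
\[
E'([\varphi,x])+E''(\delta x)=0.
\]
Pass to $\gr^{j+1}$ and apply $L\to L^{ab}$ in the argument $x$. The second
term disappears, and $\ad_x$ now commutes with cobrackets. Embed symmetric
powers of $M$ into tensor powers, and lift from $S_k$-coinvariants to
invariants. The equation becomes
\[
\sum_{i=0}^j\ \sum_{z\text{ in the $i$th factor }M}A_z(e_i)=0.
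\]
Here $e_i$ is $e$ with its distinguished factor $M$ put in position $i$,
and $A_z$ substitutes $[x,z]$ for the letter $z$ in $Y$. The equation holds
separately for each distribution of the letters among the factors. The
elements $z$ and $[x,z]$, as $z$ runs over the letters, freely generate a
Lie subalgebra. So the maps $A_z$ are injective and have independent
images. Each factor $M$ contains a letter, and therefore $e=0$. This is a
contradiction.
\end{proof}

\begin{lemma}\label{coh}
For $q=1,2$, the complex $\Q_x(\wedge^\bullet\bg,\wedge^q\bg)$, with the
differential of Lie algebra cohomology, is acyclic.
\end{lemma}

\begin{proof}
We use the acyclicity theorem of \cite{EH2}. It concerns a morphism
$X'\to X''$ in the prop of Lie coalgebras between sums of Schur functors of
positive degree. It states that the cokernel of the induced map
\[
\langle X''\otimes\wedge^\bullet L,\wedge^qL\rangle\to
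\langle X'\otimes\wedge^\bullet L,\wedge^qL\rangle
\]
is acyclic for the differential of Lie algebra cohomology. By
Proposition~\ref{gr}, the complex
$\gr^j\Q(X\otimes\wedge^\bullet\bg,\wedge^q\bg)$ is such a cokernel when
$X=\bg$ or $\wedge^2\bg$. The filtration is finite in each weight, so both
sides of \eqref{pre} give acyclic complexes. Now apply Lemma~\ref{inj}.
\end{proof}

\subsection{Quantization}

Fix a Drinfeld associator $\Psi$ \cite{Dr2}, and let $\Delta_0$ denote the
usual coproduct of an enveloping algebra. We use the following results.

\begin{theorem}\label{quant}
\begin{enumerate}
\item[(i)] {\rm\cite{EH2,SS}} There is a quasi-bialgebra
$H=(S\bg,\Delta,\Phi_H)$ whose structure maps are series in the weight with
terms in $\Q$. Its weight zero part is $U\bg$, its classical limit is
$(\delta,\varphi)$, its unit and counit $\eps$ are the standard ones, and
$\Phi_H-1$ has weight at least $2$.
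\item[(ii)] {\rm\cite{SS}} One can choose $H$ with the following property.
Let $\g$ be a finite-dimensional quasi-Lie bialgebra, $\dd=\g\oplus\g^*$
its double, and $t_\dd=\sum(e_i\otimes e^i+e^i\otimes e_i)$. Let $H_\g$ be
the value of $H$ at $(\g,\hbar\delta,\hbar^2\varphi)$. Then $H_\g$ embeds
into the twist of
\[
\bigl(U\dd\hh,\ \Delta_0,\ \Psi(\hbar t_\dd^{12},\hbar t_\dd^{23})\bigr)
\]
by an element $\F=1+O(\hbar)$. The embedding deforms $U\g\subset U\dd$, and
$\F-\F^{21}$ is a multiple of $\hbar\sum e_i\wedge e^i$ modulo $\hbar^2$.
The embedding and $\F$ are invariant under automorphisms of $\g$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) is proved in \cite{EH2} in the language of props. The construction
of \cite{SS} is written for quasi-Lie bialgebras of arbitrary dimension,
and it takes place in $\Q$ for the same reason as in \cite{EK}. The
$\dd$-modules which it uses are built on $S\g$ and $S\g\otimes S\g$. Their
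actions and coactions come from PBW reordering, so they are given by forests
of brackets, $\delta$ and $\varphi$. All later steps are compositions of
such maps and power series in them. Identities between the resulting
formulas hold in $\Q$, because they hold in all quasi-Lie bialgebras and
the proof of Proposition~\ref{gr} shows that these separate the morphisms
of $\Q$. Part (ii) is needed only to identify our associator with $\Psi$.
\end{remark}

We recall that the co-Hochschild complex of a symmetric coalgebra $SV$ has
cohomology $\wedge V$, with a homotopy that is natural in $V$ \cite{Dr1}.

\begin{proposition}\label{mu}
There is a series $\mu(x)=x+(\text{positive weight})$ in $\Q_x(\one,H)$
such that
\[
[\mu(x),\cdot\,]=\ad_x,\qquad \Delta\mu(x)=\mu(x)\otimes1+1\otimes\mu(x).
\]
\end{proposition}

\begin{proof}
For an approximation $u$ to $\mu(x)$, put $A=\ad_x-[u,\cdot\,]$ and
$B=\Delta u-u\otimes1-1\otimes u$. Suppose that both have weight at least
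$k$. For $u=x$ this holds with $k=1$. The map $A$ is a derivation of the
algebra $H$, and we let it act on tensor powers by the Leibniz rule. Since
$\ad_x$ commutes with $\Delta$ and kills $\Phi_H$,
\[
\Delta A-A\Delta=-[B,\Delta(\cdot)],\qquad
(B^{23}+B^{1,23})\Phi_H-\Phi_H(B^{12}+B^{12,3})=A\Phi_H .
\]
The second equation shows that the weight $k$ part $B_k$ is a co-Hochschild
cocycle. After changing $u$ in weight $k$, we may assume that $B_k$ lies in
$\wedge^2\bg$. For $z\in\bg$, the first equation gives
\[
\Delta_0A_kz-A_kz\otimes1-1\otimes A_kz=-[B_k,\Delta_0z].
\]
One side is symmetric and the other is skew, so both vanish. Thus $B_k$ is
invariant, and $A_k$ restricts to a derivation of $\bg$. By
Lemma~\ref{coh}, $B_k=0$ and $A_k=\ad_w$ for some $w\in\Q_x(\one,\bg)$ of
weight $k$. Replacing $u$ by $u+w$ raises $k$ by one.
\end{proof}

Now let $\g$ be a finite-dimensional Lie algebra and $Z\in(\wedge^3\g)^\g$.
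Make $\g$ a quasi-Lie bialgebra with $\delta=0$, taking for $\varphi$ the
multiple of $Z$ for which $\Alt\Phi_H\equiv\hbar^2Z$ modulo $\hbar^3$.

\begin{corollary}\label{assoc}
The map $\mu$ identifies $H_\g$ with $(U\g\hh,\Delta_0,\Phi_Z)$ for an
invariant $\Phi_Z$. If $Z=\frac14[t^{12},t^{23}]$ with $t\in(S^2\g)^\g$,
then $\Phi_Z$ is the twist of $\Psi(\hbar t^{12},\hbar t^{23})$ by an
invariant element which is symmetric modulo $\hbar^2$.
\end{corollary}

\begin{proof}
The map $\mu:\g\to H_\g$ is built from invariant tensors, so it is
equivariant. Hence $[\mu(x),\mu(y)]=\ad_x\mu(y)=\mu([x,y])$. This gives the
first statement.

In the second case, the bracket of $\xi,\xi'\in\g^*\subset\dd$ is
$\frac14[t\xi,t\xi']$. So $p(x+\xi)=x+\frac12t\xi$ is a homomorphism
$\dd\to\g$. It sends $t_\dd$ to $t$ and $\sum e_i\wedge e^i$ to $0$. Compose
$\mu$, the embedding of Theorem~\ref{quant}(ii), and $p$. We get an
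equivariant automorphism $\Theta\equiv1\bmod\hbar$ of the algebra $U\g\hh$,
which carries $(\Delta_0,\Phi_Z)$ to the twist of
$(\Delta_0,\Psi(\hbar t^{12},\hbar t^{23}))$ by $p(\F)$. This element is
invariant, so $\Theta$ commutes with $\Delta_0$ and preserves $\g\hh$.

The identity $[\Theta x,\Theta y]=\Theta[x,y]=[x,\Theta y]$ shows that
$\Theta-1$ maps $\g$ into the center of $\g\hh$, and then so does
$\Theta^{-1}-1$. If one leg of an invariant $2$-tensor is central, so is the
other. Therefore $\Theta^{-1}t-t$ has central legs. Since $\log\Psi$ is a
Lie series without linear terms, $\Theta^{-1}$ fixes
$\Psi(\hbar t^{12},\hbar t^{23})$. The required twist is $\Theta^{-1}p(\F)$.
\end{proof}

\section{The universal Poisson complex}

Let $\a$ be a Lie algebra with basis $y_1,\dots,y_n$. Write $\lambda_y$ for
the linear function on $\a^*$ defined by $y\in\a$, and put
$\lambda_i=\lambda_{y_i}$. The algebra of polynomial polyvector fields on
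$\a^*$ is $P=\C[\lambda,\theta]$, where $\theta^i=\partial/\partial\lambda_i$
has degree $1$. Let $\beta\in P$ be the bivector with
$\{\lambda_y,\lambda_z\}=\lambda_{[y,z]}$, and put $v_y=[\beta,\lambda_y]$.

Let $\T$ be the graded prop obtained from $\Q$ by freely adjoining elements
\[
\pi^\alpha_{I,q}\in\wedge^q\bg,\qquad
q\ge1,\quad I\subset\{1,\dots,n\},\quad\alpha\in\mathbb N^n,
\]
of degree $2-|I|-q$ and weight $1$. They are the Taylor coefficients of the
generic element $\pi=\sum\pi^0_{I,q}\theta^I$. The {\em total derivative}
$\partial_i$ acts on $\lambda$ as usual and raises $\alpha_i$ by one. Let $s$
be a variable of degree $0$ and weight $1$. The {\em order} of a monomial
is its degree in $\lambda$ plus the number of derivatives in it.

\begin{definition}
The space $\K$ consists of the sums $\sum_{q\ge0}k_q$, possibly infinite,
with $k_q\in P[s]\otimes\T(\one,\wedge^q\bg)$, in which the weight, the order
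and the degree are bounded. The degree is the sum of $q$ and the degrees in
$P$ and $\T$. The space $\K_x$ is defined in the same way, with linear
dependence on an element $x$ such that $\delta x=0$.
\end{definition}

The space $\K$ is a Gerstenhaber algebra. Its bracket is the sum of the
Schouten brackets of $\wedge\bg$ and of $P$, the latter computed with total
derivatives. Put $\Pi=s\beta+\pi$. It has degree $2$ and weight $1$.

Suppose that $\xi$ has no component with $q=0$. We denote by $\iota_\xi$ the
derivation which sends $\pi$ to $\xi$, commutes with total derivatives, and
kills $P[s]$ and $\Q$. Define the derivations $d$ and $D$ by
\begin{equation}\label{d}
d=\iota_\xi\ \text{ for }\ \xi=-\varphi-\delta\Pi-\tfrac12[\Pi,\Pi],
\qquad D=d+\delta+[\Pi,\cdot\,].
\end{equation}
This $\xi$ is admissible because $[\beta,\beta]=0$. The axioms of a
quasi-Lie bialgebra and the Jacobi identity give $d^2=0$ and $D^2=0$. Both
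differentials raise the degree and the weight by one.

The Lie algebra $\mathfrak{gl}_n$ of linear vector fields acts on $\K$ by
\begin{equation}\label{act}
v\cdot k=[v,k]-\iota_{[v,\pi]}k .
\end{equation}
This is the tensorial action on all indices. We let $y\in\a$ act by $v_y$.
Since $v_y$ preserves $\beta$, this action commutes with $D$.

\begin{theorem}\label{acyclic}
\begin{enumerate}
\item[(i)] For every finite-dimensional $\a$-module $V$, the complex
$\Hom_\a(V,\K)$ has no cohomology in positive degrees.
\item[(ii)] The complex $\K_x$ is acyclic.
\end{enumerate}
\end{theorem}

\begin{proof}
All filtrations below are finite in each weight, except the one by $q$.

{\em Step 1: reduction to $s=0$.} For the filtration by powers of $s$, the
associated graded complex is $(\K/s\K)[s]$. The differential of $\K/s\K$
commutes with $\mathfrak{gl}_n$. This space is a semisimple
$\mathfrak{gl}_n$-module, since only finitely many irreducible
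representations occur when the weight and the order are bounded. So (i)
follows if $H(\K/s\K)=\C$, for then $\K/s\K$ is equivariantly homotopy
equivalent to $\C$. Part (ii) also reduces to $s=0$. We set $s=0$ from now on.

{\em Step 2: the linearized complex.} Filter by the total number of
generators $\pi$ and $\varphi$. What remains of $D$ is postcomposition with
$\delta$, together with $d\pi=-\varphi-\delta\pi$. By Proposition~\ref{gr},
the associated graded complex is a sum of complexes
\begin{equation}\label{lin}
\prod_q\langle S^NW,\wedge^qL\rangle,\qquad W=\bigoplus_{\alpha,I}W_{\alpha,I},
\end{equation}
tensored with $P$ and split according to the order. For
$(\alpha,I)\ne(0,\emptyset)$, the complex of functors $W_{\alpha,I}$ is a
shift of $(\wedge^{\ge1}L,\CE)$. The complex $W_{0,\emptyset}$ is
$\wedge^{\ge1}L\oplus M$, with the projection $\wedge^3L\to M$ added to the
differential.

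Let $\overline W$ be the sum of the correspondingly shifted copies of
$L^{ab}$ over $(\alpha,I)\ne(0,\emptyset)$. By \eqref{CE}, there is a
quasi-isomorphism
\[
W\to W'=\overline W\oplus(\wedge^2L\to L).
\]
On $W_{0,\emptyset}$ it is the identity on $\wedge^2L$ and $L$, it is $-\CE$
on $M$, and it is zero elsewhere. It induces a quasi-isomorphism on
\eqref{lin}, because it does so for each $q$ and the filtration by $q$ is
complete. The kernel of $S^NW'\to S^N\overline W$ is a bounded complex whose
terms are sums of direct summands of functors $L\otimes F$. By
Lemma~\ref{free} it contributes nothing. Hence
\begin{equation}\label{red}
\prod_q\langle S^NW,\wedge^qL\rangle\to
\prod_q\langle S^N\overline W,\wedge^qL\rangle
\quad\text{is a quasi-isomorphism.}
\end{equation}

{\em Step 3: proof of {\rm(ii)}.} Allow one more free argument in $X=\bg$ or
$X=\wedge^2\bg$. Then $S^NW'$ is replaced by $X\otimes S^NW'$, to all of whose
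terms Lemma~\ref{free} applies. So the resulting two complexes are acyclic.
By Lemma~\ref{inj}, $\K_x$ is the cokernel of an injective map between them.

{\em Step 4: comparison with the de Rham complex.} Let
$\Omega=\C[\lambda,\theta,D\lambda,D\theta]$ be the de Rham algebra of the
graded algebra $P$. Its cohomology is $\C$. The inclusion $P\subset\K$ extends
to a morphism of differential graded algebras $\kappa:\Omega\to\K$. We show
that $\kappa$ is a quasi-isomorphism.

Introduce a grading $\nu$ by $\nu(\theta^i)=-1$ and
$\nu(\pi^\alpha_{I,q})=|I|$, with $\nu=0$ on $\lambda$ and $\Q$. Then
$D=D_0+D_1$. The part $D_1$ collects the terms which use the bracket of $P$,
and it raises $\nu$ by one. The part $D_0$ preserves $\nu$ and is $P$-linear.
The map $\kappa$ respects $\nu$ if we put $\nu(D\lambda_i)=1$ and
$\nu(D\theta^i)=0$, and $D_0=0$ on $\Omega$. It therefore suffices to treat
$D_0$.

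Filter further by the degree in $\theta$. The associated graded map is the
tensor product of $P$ with a map $\C[D\lambda,D\theta]\to\K'$. Here $\K'$ is
the bounded part of $\prod_q\T(\one,\wedge^q\bg)$, with the differential
induced by $D_0$ at $\theta=0$, and
\begin{equation}\label{gens}
D\lambda_i\mapsto\pm\sum_q\pi^0_{\{i\},q},\qquad
D\theta^i\mapsto\pm\sum_q\partial_i\pi^0_{\emptyset,q}.
\end{equation}

In $\K'$ set to zero $\delta$, $\varphi$, $\pi^0_{\emptyset,1}$, and all
$\pi^\alpha_{I,q}$ with $q\ge2$. This is compatible with the differential. The
quotient is $\wedge\mathbb L$, where $\mathbb L$ is the free graded Lie algebra
on the $\pi^\alpha_{I,1}$ with $(\alpha,I)\ne(0,\emptyset)$. For the filtration
of Step 2, the quotient map induces \eqref{red}. So it is a quasi-isomorphism.

The differential of $\mathbb L$ expresses the equation $d\pi=-\frac12[\pi,\pi]$
for a generic element $\pi$ with coefficients in the maximal ideal of
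$\C[[\lambda,\theta]]$. In other words, $\mathbb L$ is the Lie cobar construction
of a cofree cocommutative coalgebra. By Koszul duality between commutative and
Lie algebras \cite{LV}, its cohomology is spanned freely by the $2n$ generators
with $|\alpha|+|I|=1$. Thus $H(\wedge\mathbb L)$ is the free graded commutative
algebra on these generators. Up to sign they are the images of the elements
\eqref{gens}.
\end{proof}

\section{The universal star-product}

\subsection{Polydifferential operators}

An element of $H^{\otimes q}$ is the same as a morphism of left $H$-modules
$H\to H^{\otimes q}$, where tensor products are bracketed from the left.
Composition of such morphisms, followed by rebracketing, makes the spaces
$\T(\one,H^{\otimes q})$, $q\ge0$, into a nonsymmetric operad. For example, if
$u,u'\in H^{\otimes2}$, then
\begin{equation}\label{comp}
u\circ_1u'=u^{12,3}\,u'^{\,12},\qquad
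u\circ_2u'=\Phi_H^{-1}u^{1,23}\,u'^{\,23}.
\end{equation}
The total derivatives act on it by commuting derivations. Hence the spaces
\[
\mathcal E(q)=\C[\lambda,s]\otimes\C[\partial_1,\dots,\partial_n]^{\otimes q}
\otimes\T(\one,H^{\otimes q})
\]
also form an operad, in which the second factors are composed as
polydifferential operators by the Leibniz rule.

Let $\CC$ be the space of series in the weight whose terms are elements of
$\prod_q\mathcal E(q)$ of bounded order. The degree is $q$ plus the degree in
$\T$. The Gerstenhaber bracket $[\ ,\ ]$ of the operad \cite{LV} makes $\CC$ a
graded Lie algebra with a bracket of degree $-1$, on which $d$ acts as a
derivation. We write $[\ ,\ ]_j$ for the part of the bracket which raises the
weight by $j$. We define $\CC_x$ similarly, and let $\a$ act by \eqref{act}.

Let $\bm=1\otimes1\in\mathcal E(2)$ be the commutative product. We need three
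facts.

(a) The map $b=[\bm,\cdot\,]_0$ is the co-Hochschild differential of the
symmetric coalgebra on $\bg\oplus\bigoplus\C\partial_i$. So antisymmetrization
$\chi:\K\to\CC$ identifies $\K$, weight by weight, with the cohomology of $b$.
There is an equivariant homotopy, and $[\ ,\ ]_0$ induces the Schouten bracket.
We use the signs for which this holds. In particular, $\chi$ sends a bivector to
one half of its bracket, and $[\beta,f]=\{f,\cdot\}$ for a function $f$.

(b) The map $[\bm,\cdot\,]_1$ is a derivation of the cup product. It kills
functions and the $\partial_i$, and on $\bg$ it is given by the weight one part
of $\Delta$. So it induces a multiple of $\delta$ on cohomology.

(c) We have $\frac12[\bm,\bm]=1-\Phi_H^{-1}$. This starts in weight $2$ with a
cocycle whose class is a multiple of $\varphi$.

We normalize $\delta$ and $\varphi$ so that both multiples are $1$. This agrees
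with $\delta^2=[\varphi,\cdot\,]$, by the Jacobi identity in $\CC$.

Consider an $\a$-invariant element of degree $2$ of the form
\begin{equation}\label{form}
m=\bm+\chi(\Pi)+(\text{weight}\ge2).
\end{equation}
Put $\nabla=d+[m,\cdot\,]$ and $R(m)=dm+\frac12[m,m]$. Then $\nabla R(m)=0$ and
$\nabla^2=[R(m),\cdot\,]$, and $R(m)$ has weight at least $2$. Expanding by
weight, $\nabla=b+\nabla_1+\cdots$, where $\nabla_1$ anticommutes with $b$ and
induces $D$ on $\K$.

\begin{lemma}\label{lift}
Let $c$ be an element of $\Hom_\a(V,\CC)$ or of $\CC_x$, of positive degree and
of weight at least $k$. Suppose that $\nabla c$ has weight at least $k+2$. Then
there is $c'$ in the same space, of weight at least $k-1$, such that
$c-\nabla c'$ has weight at least $k+1$.
\end{lemma}

\begin{proof}
We have $bc_k=0$ and $\nabla_1c_k=-bc_{k+1}$. So the class of $c_k$ is a
$D$-cocycle. By Theorem~\ref{acyclic} it equals $Da$ for some $a$. Then
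$c_k=\nabla_1\chi(a)+bc''$, and we take $c'=\chi(a)+c''$.
\end{proof}

\begin{proposition}\label{MC}
There is an $\a$-invariant $m$ of the form \eqref{form} with $R(m)=0$.
\end{proposition}

\begin{proof}
By (a), (b) and (c), the weight two part of $R(m)$ has the class
$d\Pi+\varphi+\delta\Pi+\frac12[\Pi,\Pi]$, which is zero by \eqref{d}. So it can
be removed by a choice of the weight two part of $m$. Suppose that $R(m)$ has
weight at least $k\ge3$. Apply Lemma~\ref{lift} to $c=R(m)$. Then
\[
R(m-c')=c-\nabla c'+\tfrac12[c',c']
\]
has weight at least $k+1$, because $2k-2\ge k+1$. The corrections converge and
preserve the form \eqref{form}.
\end{proof}

We fix such an $m$. Now $\nabla^2=0$. By iterating Lemma~\ref{lift}, every
$\nabla$-cocycle of positive degree in $\Hom_\a(V,\CC)$ or $\CC_x$ is a
coboundary.

\subsection{The momentum map}

Let $\xi$ have degree $1$ and no component with $q=0$. Evaluating on $\pi$ shows
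that $d\iota_\xi+\iota_\xi d=\iota_{D\xi}$. Applying $\iota_\xi$ to the equation
$R(m)=0$, we get
\begin{equation}\label{tangent}
\nabla(\iota_\xi m)=\iota_{D\xi}m .
\end{equation}

\begin{proposition}\label{moment}
\begin{enumerate}
\item[(i)] The element $\iota_xm-\mu(x)$ is a coboundary in $\CC_x$.
\item[(ii)] Put $\xi_y=[\pi,\lambda_y]$. There is an equivariant linear map
$y\mapsto\ell_y$ from $\a$ to the degree zero part of $\CC$ such that
\[
\ell_y=\lambda_y+(\text{positive weight}),\qquad
\nabla\ell_y=sv_y+\iota_{\xi_y}m .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We have $Dx=-[x,\pi]$. Since $\ad_x$ commutes with the operations of $\Q$,
\[
\iota_{Dx}m=-\ad_xm .
\]
By Proposition~\ref{mu}, the Gerstenhaber bracket of $\mu(x)$ with
$u\in\mathcal E(q)$ is
\[
\Bigl(\sum_i\mu(x)^{(i)}\Bigr)u-u\Bigl(\sum_i\mu(x)^{(i)}\Bigr)=\ad_xu .
\]
So $\nabla\mu(x)=-\ad_xm$. By \eqref{tangent}, $\iota_xm-\mu(x)$ is a cocycle,
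and hence a coboundary.

(ii) We have $D\lambda_y=sv_y+\xi_y$, and so $D\xi_y=-sDv_y=s[v_y,\pi]$. By
\eqref{tangent} and the invariance of $m$,
\[
\nabla(\iota_{\xi_y}m)=s\,\iota_{[v_y,\pi]}m=s[v_y,m]=-\nabla(sv_y).
\]
Thus $y\mapsto sv_y+\iota_{\xi_y}m$ is a cocycle in $\Hom_\a(\a,\CC)$. Its leading
term is $\chi(D\lambda_y)$. So it is a coboundary, and in the first application
of Lemma~\ref{lift} we may take $a=\lambda_y$.
\end{proof}

\section{Arbitrary dynamical $r$-matrices}

Let $\g$ be a finite-dimensional Lie algebra, $\a\subset\g$ any Lie subalgebra,
and $Z\in(\wedge^3\g)^\g$. Let $\OO$ be the algebra of holomorphic, meromorphic or
rational functions on a domain in $\a^*$, or of formal power series at a point.
The Lie algebra $\a$ acts on $\OO$ by the vector fields $v_y$. We write
$x\wedge y=x\otimes y-y\otimes x$ and $\R_k=(\OO\otimes\wedge^k\g)^\a$.

A {\em dynamical $r$-matrix} for $(\g,\a,Z)$ is an element $r\in\R_2$ such that
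\begin{equation}\label{cdybe}
\CYB(r)-\Alt(dr)=Z,
\end{equation}
where
\begin{align*}
\CYB(r)&=[r^{12},r^{13}]+[r^{12},r^{23}]+[r^{13},r^{23}],\\
\Alt(dr)&=\sum_i\bigl(y_i^{(1)}\partial_ir^{23}-y_i^{(2)}\partial_ir^{13}
+y_i^{(3)}\partial_ir^{12}\bigr).
\end{align*}

Let $\star$ be the PBW star-product on $\OO\hh$. It is transported by
symmetrization from the algebra with relations
$\lambda_y\star\lambda_z-\lambda_z\star\lambda_y=\hbar\lambda_{[y,z]}$, and for
abelian $\a$ it is the usual product. For $f\in\OO$ put
\[
f(\lambda+\hbar h)=\sum_k\frac{\hbar^k}{k!}\sum_{i_1,\dots,i_k}
\partial_{i_1}\cdots\partial_{i_k}f\otimes y_{i_1}\cdots y_{i_k}.
\]
An {\em associator} for $Z$ is a $\g$-invariant element
$\Phi\in1+\hbar^2(U\g)^{\otimes3}\hh$ which satisfies the pentagon and counit
identities, with $\Alt\Phi\equiv\hbar^2Z$ modulo $\hbar^3$.

\begin{definition}
A {\em quantization} of $r$ with associator $\Phi$ is an element
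$J\in1+\hbar(\OO\otimes U\g\otimes U\g)^\a\hh$ such that
$(\eps\otimes1)J=(1\otimes\eps)J=1$, $J-J^{21}\equiv\hbar r$ modulo $\hbar^2$, and
\begin{equation}\label{dte}
J^{12,3}(\lambda)\star J^{12}(\lambda+\hbar h^{(3)})
=\Phi^{-1}J^{1,23}(\lambda)\star J^{23}(\lambda).
\end{equation}
\end{definition}

We follow the signs of \cite{EE1,C,AC}. The substitution
$(\hbar,r)\mapsto(-\hbar,-r)$ turns \eqref{cdybe} and \eqref{dte}, for $Z=0$ and
$\Phi=1$, into the equations of \cite{EN}.

An element $g\in1+\hbar(\OO\otimes U\g)^\a\hh$ with $\eps(g)=1$ acts on
quantizations by the {\em gauge transformation} $J\mapsto J^g$, where
\[
\Delta_0(g)\star J=J^g\star g^1(\lambda+\hbar h^{(2)})\star g^2 .
\]
A {\em formal deformation} of $r$ is a solution $r_\hbar\in r+\hbar\R_2\hh$ of
\eqref{cdybe}. Gauge transformations of formal deformations are the exponentials
of the vector fields
\[
r_\hbar\mapsto[\xi,r_\hbar]+\sum_iy_i\wedge\partial_i\xi,\qquad\xi\in\hbar\R_1\hh .
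\]

\begin{theorem}\label{main}
For every finite-dimensional Lie algebra $\g$ and every $Z\in(\wedge^3\g)^\g$,
there is an associator $\Phi$ for $Z$ with the following properties.
\begin{enumerate}
\item[(i)] For every subalgebra $\a\subset\g$, every dynamical $r$-matrix $r$ for
$(\g,\a,Z)$ has a quantization $J(r)$ with associator $\Phi$. The coefficients of
$J(r)$ are polynomials in $\lambda$, the components of $r$, and their derivatives.
\item[(ii)] The map $r_\hbar\mapsto J(r_\hbar)$ induces a bijection from the gauge
classes of formal deformations of $r$ to the gauge classes of quantizations of $r$
with associator $\Phi$.
\item[(iii)] If $Z=\frac14[t^{12},t^{23}]$ with $t\in(S^2\g)^\g$, one can take
$\Phi=\Psi(\hbar t^{12},\hbar t^{23})$ for any Drinfeld associator $\Psi$. In
particular, one can take $\Phi=1$ if $Z=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $Z=0$, a classification as in (ii) was conjectured in \cite{X1}. It was obtained
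for nondegenerate $r$ in \cite{X1,AC} and for formal $r$ over a base with an
invariant complement in \cite{C}. For $Z=0$, another natural approach to (i) is to
combine \cite{AC} with the equivariant formality theorems \cite{Do,ENST}. Those
theorems do not cover $Z\ne0$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{main}]
We take $\Phi=\Phi_Z$ and identify $H_\g$ with $U\g\hh$ as in
Corollary~\ref{assoc}.

We begin with (i). Let $\A=\OO\otimes(U\g)^*$ be the algebra of functions on the
product of the base and the formal group of $\g$. The Lie algebra $\g$ acts on it by
left invariant vector fields, and $\a$ acts on it diagonally. We denote the diagonal
action by $y\cdot u$. Below $a,a',a''\in(U\g)^*$ and $f,f'\in\OO$. Define an
$\a$-invariant bracket on $\A$, as in \cite{X2}, by
\[
\{\lambda_y,\lambda_z\}=\lambda_{[y,z]},\qquad\{\lambda_y,a\}=ya,\qquad
\{a,a'\}=r(a,a').
\]
Then $\{\lambda_y,u\}=y\cdot u$. So the cyclic sum of $\{\{u,u'\},u''\}$ vanishes if
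one argument is $\lambda_y$. On $a,a',a''$ it is given by $\Alt(dr)-\CYB(r)=-Z$.

Define the specialization $\ev$ by sending $\bg$ to $(\g,0,\hbar^2\varphi)$, $s$ to
$\hbar$, and $\Pi$ to $\hbar$ times the bivector of this bracket. The generators of
$\T$ of nonzero degree go to zero. The computation just made says that
$\ev(\varphi+\frac12[\Pi,\Pi])=0$. Hence $\ev\circ\,d=0$.

By degree, $\ev(m)$ is a bidifferential operator. It defines an $\a$-invariant product
\[
u*u'=uu'+\tfrac\hbar2\{u,u'\}+O(\hbar^2)
\]
on $\A\hh$, which satisfies
\begin{equation}\label{qa}
\ev(m)\circ_1\ev(m)=\ev(m)\circ_2\ev(m),
\end{equation}
with $\Phi^{-1}$ inserted as in \eqref{comp}. The counit kills $\Phi-1$ in each
factor. So $*$ is associative whenever one of the three arguments lies in $\OO\hh$.
Since $\T(\one,\one)=\C$, the restriction of $*$ to $\OO\hh$ has polynomial
coefficients and does not depend on $r$. For the same reason $\ev(\ell_y)$, which we
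again call $\ell_y$, lies in $S\a\hh$ and does not depend on $r$.

\begin{lemma}\label{qmm}
For $y\in\a$ and $u\in\A\hh$ we have $\ell_y*u-u*\ell_y=\hbar\,y\cdot u$.
\end{lemma}

\begin{proof}
Since $\delta=0$ on $\g$, we may specialize $x$ to $y$. An element of degree zero in
$\CC_x$ specializes to zero: only its component with $q=0$ could survive, and there
are no operations with an input and no output. So Proposition~\ref{moment}(i) gives
$\ev(\iota_xm)=y$. The map $\ev\circ\,\iota_\xi$ depends only on $\ev(\xi)$, and
$\ev(\xi_y)=\hbar y$. Now Proposition~\ref{moment}(ii) gives
$[\ev(m),\ell_y]=\hbar(v_y+y)$, which is the claim.
\end{proof}

Next we bring $*$ to a normal form, following \cite[Section 1]{AC}. Lift $1$ to an
idempotent $e$ of $(S\a\hh,*)$. Left and right multiplication by $e$ on $\A\hh$ are
idempotent operators congruent to the identity, so $e$ is a unit. Being a unit, it is
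$\a$-invariant. After conjugating $*$ by ordinary multiplication by $e$, we may assume
that $e=1$.

By Lemma~\ref{qmm} and the equivariance of $\ell$, we have
$\ell_y*\ell_z-\ell_z*\ell_y=\hbar\ell_{[y,z]}$. So $\lambda_y\mapsto\ell_y$ defines an
equivariant homomorphism $\psi=1+\sum\hbar^k\psi_k$ from $(S\a\hh,\star)$ to
$(S\a\hh,*)$. Each $\psi_k$ is a differential operator. Indeed, by induction on $k$, the
identity $\psi(\lambda_i\star f)=\ell_i*\psi(f)$ shows that all the commutators
$[\psi_k,\lambda_i]$ are differential operators. Thus $\psi$ extends to $\OO\hh$.

The formula $T(af)=a*\psi(f)$ defines an $\a$-invariant series $T=1+O(\hbar)$ of
differential operators on $\A$, invariant under left translations. Replace $*$ by
$T^{-1}(T(\cdot)*T(\cdot))$. Equation \eqref{qa} is preserved, and now
\[
f*f'=f\star f',\qquad a*f=af,\qquad \lambda_y*u-u*\lambda_y=\hbar\,y\cdot u .
\]
It follows that $\lambda_y*(af)=a\,(\lambda_y\star f)+\hbar(ya)f$. Iterating, we get
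$f*a=f(\lambda+\hbar h)a$ when $f$ is a power of $\lambda_y$. Both sides are
differential operators in $f$, so this holds for all $f$.

Define $J=J(r)$ by $a*a'=J(a,a')$. Then
\begin{equation}\label{normal}
(af)*(a'f')=\bigl(J\star f(\lambda+\hbar h^{(2)})\star f'\bigr)(a,a').
\end{equation}
By \eqref{normal}, the products $(a*a')*a''$ and $a*(a'*a'')$ are given by
$J^{12,3}\star J^{12}(\lambda+\hbar h^{(3)})$ and $J^{1,23}\star J^{23}$. So \eqref{qa}
gives \eqref{dte}. The element $J$ is invariant because $*$ is, and it is counital
because $1$ is the unit. Conjugation does not change the commutator modulo $\hbar^2$, so
$J-J^{21}\equiv\hbar r$. All the steps are polynomial in $\lambda$ and the derivatives of
$r$. This proves (i).

We turn to (ii). The formulas above define $J(r_\hbar)$ for every $r_\hbar\in\R_2\hh$. We
need three properties of this map.

(A) For $\sigma\in\R_2$ and $k\ge1$,
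\[
J(r_\hbar+\hbar^k\sigma)=J(r_\hbar)+\tfrac12\hbar^{k+1}\sigma+O(\hbar^{k+2}).
\]
Indeed, $\ev(m)$ changes in this way by \eqref{form}. The operator $T$ changes only by
$O(\hbar^{k+2})$, since $\sigma$ vanishes when one argument lies in $\OO$.

(B) Suppose that $r_\hbar$ satisfies \eqref{cdybe} modulo $\hbar^k$. Then
$\ev\circ\,d\equiv0$ modulo $\hbar^{k+2}$, so the conclusions of the proof of (i) hold
modulo $\hbar^{k+2}$. Moreover, by Proposition~\ref{MC},
\begin{equation}\label{defect}
\tfrac12[\ev(m),\ev(m)]\equiv\chi\ev\bigl(\varphi+\tfrac12[\Pi,\Pi]\bigr)
\pmod{\hbar^{k+3}}.
\end{equation}

(C) Suppose that $r_\hbar$ is a solution and $\xi\in\hbar^k\R_1\hh$ with $k\ge1$. Then
$J(e^\xi r_\hbar)=J(r_\hbar)^g$ for some $g\equiv1+\xi$ modulo $\hbar^{k+1}$.

To see this, let $m_\tau$ be the specialization of $m$ at $e^{\tau\xi}r_\hbar$. Along this
path the derivative of $\Pi$ is $[\xi,\Pi]$. The computation which gave \eqref{tangent}
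shows that $\dot m_\tau=[u_\tau,m_\tau]$, where $u_\tau=\xi+O(\hbar^{k+1})$ is the
specialization of $\iota_\xi m$. The operator $u_\tau$ is $\a$-invariant. It kills $\OO$,
since each of its terms has an output in $\g$. Integrating, we get an invariant isomorphism
from $m_0$ to $m_1$ which is the identity on $\OO\hh$. The operators $T$ at $\tau=0$ and
$\tau=1$ agree modulo $\hbar^{k+1}$. So the two normal forms are related by an isomorphism
$1+\xi+O(\hbar^{k+1})$ which is again the identity on $\OO\hh$. Such an isomorphism commutes
with right multiplication by $\OO\hh$, and is therefore given by an element $g$ as above.
By \eqref{normal}, its multiplicativity means that $J(e^\xi r_\hbar)=J(r_\hbar)^g$.

By (C), the map in (ii) is well defined. To prove that it is injective, let
$J(r')=J(r'')^g$ with $g=1+\hbar^kg_k+\cdots$ and $k\ge1$. Then
\[
J(r')-J(r'')\equiv\hbar^k(\Delta_0g_k-g_k\otimes1-1\otimes g_k)\pmod{\hbar^{k+1}}.
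\]
The right side is symmetric. By (A), the leading term of the left side is skew. So both
sides vanish modulo $\hbar^{k+1}$, which means that $r'\equiv r''$ modulo $\hbar^k$ and
$g_k\in\R_1$. By (C), replacing $r''$ with $e^{\hbar^kg_k}r''$ raises $k$ by one. These gauge
transformations converge, so $r'$ and $r''$ are equivalent.

To prove surjectivity, let $J$ be a quantization of $r$. Suppose that $r_\hbar$ satisfies
\eqref{cdybe} modulo $\hbar^k$ and that $J\equiv J(r_\hbar)$ modulo $\hbar^{k+1}$. For $k=0$
this holds with $r_\hbar=r$. By (B), both elements satisfy \eqref{dte} modulo $\hbar^{k+2}$.
So the coefficient of $\hbar^{k+1}$ in their difference is a co-Hochschild cocycle. It equals
\[
\tfrac12\sigma+\Delta_0w-w\otimes1-1\otimes w
\]
with $\sigma\in\R_2$, $w\in(\OO\otimes U\g)^\a$ and $\eps(w)=0$. If $k=0$, then $\sigma=0$.
Replace $r_\hbar$ by $r_\hbar+\hbar^k\sigma$ and transform $J$ by $1-\hbar^{k+1}w$. Now
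$J\equiv J(r_\hbar)$ modulo $\hbar^{k+2}$.

Formula \eqref{normal}, applied to the twist $J$, defines a product satisfying \eqref{qa}
\cite[Section 1]{AC}. Undoing the conjugations, we see that $\ev(m)$ agrees modulo
$\hbar^{k+2}$ with an exact solution of \eqref{qa}. Hence the coefficient of $\hbar^{k+2}$ on
the left of \eqref{defect} is a coboundary. Since $\chi$ is injective on cohomology, $r_\hbar$
satisfies \eqref{cdybe} modulo $\hbar^{k+1}$. The induction continues, and in the limit $J$ is
equivalent to $J(r_\hbar)$ for a formal deformation $r_\hbar$. This proves (ii).

Finally, in the situation of (iii), let $\F$ be the invariant twist of
Corollary~\ref{assoc}. The map $J\mapsto\F^{-1}J$ is a bijection from quantizations with
associator $\Phi_Z$ to quantizations with associator $\Psi(\hbar t^{12},\hbar t^{23})$. It
commutes with gauge transformations. So (i) and (ii) hold for the latter associator too, and
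the proof is complete.
\end{proof}

The following consequence answers the question on quasitriangular $r$-matrices raised at the
end of \cite{C}.

\begin{corollary}
Let $\rho\in(\OO\otimes\g\otimes\g)^\a$ satisfy $\CYB(\rho)=\Alt(d\rho)$, and suppose that
$\rho+\rho^{21}=t\in(S^2\g)^\g$. Then there is an element $R=1+\hbar\rho+O(\hbar^2)$ of
$(\OO\otimes U\g\otimes U\g)^\a\hh$ such that
\begin{multline*}
R^{12}(\lambda)\star R^{13}(\lambda+\hbar h^{(2)})\star R^{23}(\lambda)\\
=R^{23}(\lambda+\hbar h^{(1)})\star R^{13}(\lambda)\star R^{12}(\lambda+\hbar h^{(3)}).
\end{multline*}
\end{corollary}

\begin{proof}
The function $r=\rho-t/2$ is a dynamical $r$-matrix for $Z=\frac14[t^{12},t^{23}]$. Quantize it
by Theorem~\ref{main}(iii). The element $e^{\hbar t/2}$ is an $R$-matrix for the Drinfeld
associator, so $R=(J^{21})^{-1}\star e^{\hbar t/2}J$ satisfies the equation \cite{EE1}.
\end{proof}

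\begin{remark}
The theorem cannot hold for every associator. Let $\g$ be abelian with basis $x_1,x_2,x_3$, and
let $\a=0$, $Z=0$ and $r=0$. Then $\Phi=\exp(\hbar^4x_1\otimes x_2\otimes x_3)$ is an associator
for $Z$. Equation \eqref{dte} would make $\log\Phi$ a co-Hochschild coboundary, which it is not.
\end{remark}

\end{document}
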